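# Spencer's conjecture and the Hartogs phenomenon for elliptic systems with smooth coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spencer's conjecture asserts that the compatibility complex of a formally integrable elliptic system with smooth coefficients is locally exact. We prove that it is true in dimensions $n\le 3$ and false in every dimension $n\ge4$. More precisely, let $d$ be the dimension of the complex characteristic cone. Exactness in degree $q\ge1$ holds for all such systems if and only if $q\ge\min(d,\lfloor n/2\rfloor)$. We also show that the Hartogs extension theorem, proved by Palamodov for analytic coefficients when $d\le n-2$, persists for smooth coefficients exactly when $2d<n$. The counterexamples have constant principal part and exist in every non-analytic Gevrey class.

## 1. Introduction

Let $P$ be an $s\times r$ matrix of differential operators of order $k\geq 1$, with complex $C^\infty$ coefficients on an open subset of $\mathbb R^n$. For $j\ge k$, let $\mathcal R_j$ be the set of $j$-jets of $u$ for which the $(j-k)$-jet of $Pu$ vanishes. The operator is *formally integrable* if each $\mathcal R_j$ is a vector bundle and each projection $\mathcal R_{j+1}\to\mathcal R_j$ is onto.

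The *characteristic cone* $V_x\subset\mathbb C^n$ is the set of $\xi$ at which the principal symbol at $x$ is not injective. Put $d=\dim_{\mathbb C}V_x$. The operator is *elliptic* if $V_x\cap\mathbb R^n=\{0\}$ for all $x$. In that case $d\le n-1$.

Let $\mathcal D$ be the ring of germs at $x$ of differential operators with smooth coefficients, and put
$$\mathcal M=\mathcal D^r/\mathcal D^sP,\qquad \mathcal H^q(P)_x=\operatorname{Ext}^q_{\mathcal D}(\mathcal M,C^\infty_x).$$
A formally exact compatibility complex dualizes to a free resolution of $\mathcal M$. So these groups are the local cohomology of any such complex, and of the Spencer sequence [G, Ma, Sp]. In particular, $\mathcal H^1(P)_x=0$ means that $Pu=f$ is solvable near $x$ whenever $f$ satisfies the compatibility conditions, that is, $Qf=0$ for every $Q$ with $QP=0$.

**Spencer's conjecture** (see [Sp, T]). *If $P$ is formally integrable and elliptic, then $\mathcal H^q(P)_x=0$ for all $q\ge1$.*

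We say that $P$ has the *Hartogs property at $x$* if every open neighbourhood $W$ of $x$ contains a neighbourhood $W'$ of $x$ such that the following holds. For every compact $K\subset W'$, every solution of $Pu=0$ on $W\setminus K$ agrees, outside a compact subset of $W$, with a solution on $W$.

### Previous results

Without ellipticity, local exactness fails by Lewy's example [L]. It is known in the following cases:

- constant coefficients (Ehrenpreis, Malgrange, Palamodov; see [P1]);
- elliptic systems with analytic coefficients (Spencer [Sp], Andreotti–Nacinovich [AN]);
- elliptic systems of vector fields and related first order scalar systems (Nirenberg [N1], Hörmander [H1]; see also [JYY]);
- elliptic systems satisfying an additional estimate (MacKichan [Mk], Sweeney [Sw]).

The general conjecture has been open since the 1960s; see for instance [T, Kh]. I know of no earlier counterexample, and of no earlier proof for $n=3$.

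The Hartogs property for constant coefficients goes back to Ehrenpreis [E]; see also [P1]. Palamodov [P2] proved it for elliptic systems with analytic coefficients and $d\le n-2$. His proof rests on the analytic case of Spencer's conjecture.

### New results

Write $G^\sigma$ for the Gevrey class of order $\sigma$. A system of scalar equations of different orders is regarded as an operator of a single order by adjoining derivatives of the equations (Lemma 2.1).

**Theorem A.** *Let $\sigma>1$ and $\varepsilon>0$. There are a closed set $\Gamma\subset\mathbb C$, whose complement has area less than $\varepsilon$, and a scalar operator*
$$T=\partial_{\bar w}^{\,m}+(\text{terms of order}<m)$$
*on $\mathbb R^4=\mathbb C_z\times\mathbb C_w$, with $G^\sigma$ coefficients and commuting with $\partial_{\bar z}$, with the following properties. The system $P=(\partial_{\bar z},T)$ is elliptic and formally integrable, and at every $x\in\mathbb C\times\Gamma$:*

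(a) *$\mathcal H^1(P)_x$ is infinite dimensional. There is $g\in G^\sigma(\mathbb R^4)$, independent of $x$, such that the system $\partial_{\bar z}u=0$, $Tu=g$ satisfies all compatibility conditions and has no distribution solution near $x$.*

(b) *Every power series in $z,w$ centred at $x$ is a formal solution of $Pu=0$, but every actual solution near $x$ vanishes to infinite order at $x$.*

(c) *The Hartogs property fails at $x$.*

Thus the Cartan–Kähler theorem has no smooth analogue even for linear elliptic systems. The next two theorems determine what survives.

**Theorem B.** *Fix $0\le d\le n-1$ and $q\ge1$. Then $\mathcal H^q(P)_x=0$ for every formally integrable elliptic operator with smooth coefficients in $n$ variables and $\dim V_x=d$ if and only if*
$$q\ \ge\ \min\bigl(d,\lfloor n/2\rfloor\bigr).$$
*In particular, Spencer's conjecture holds for the pair $(n,d)$ if and only if $n\le3$ or $d\le1$.*

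**Theorem C.** *Fix $0\le d\le n-2$. Every formally integrable elliptic operator with smooth coefficients in $n$ variables and $\dim V_x=d$ has the Hartogs property at $x$ if and only if $2d<n$.*

The set $\mathbb C\times\Gamma$ in Theorem A is nowhere dense. We do not decide whether local exactness always holds on a dense open set.

### Method

Pliś [Pl] found smooth elliptic equations with compactly supported solutions. Shrinking such an example to a small disc makes its lower order coefficients large. We let the Euler operator $z\partial_z$ supply the large factor. A tiny perturbation $N^{-1}A(w,\partial)\,z\partial_z$ acts on the coefficient of $z^N$ as $A$ does. Infinitely many shrinking examples therefore fit into one smooth system. Accumulating obstructions at a point is in the spirit of Lewy [L] and Nirenberg [N2].

For the positive results, we solve constant coefficient systems without loss of derivatives on a thin cross-polytope in general position. Exactness without loss is stable under perturbation.

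## 2. Formal preliminaries

Put $S=\mathbb C[\xi_1,\dots,\xi_n]$ and $\mathcal O=C_x^\infty$. Let $\mathcal D_j\subset\mathcal D$ consist of the operators of order at most $j$, so that $\operatorname{gr}\mathcal D=\mathcal O\otimes S$.

Consider the modules $\mathcal M_j=\mathcal D_j^r/\mathcal D^s_{j-k}P$ for $j\geq k$. Their fibres are dual to those of $\mathcal R_j$. So formal integrability means that, at every point, each $\mathcal M_j$ is free over $\mathcal O$ and injects into $\mathcal M_{j+1}$ with free quotient.

**Lemma 2.1.** *Let $P_1,\dots,P_c$ be commuting scalar operators of orders $m_i\geq 1$. Suppose that their principal symbols $p_i$ have constant coefficients and form a regular sequence in $S$. For $k\ge\max m_i$, the operator $P=(\partial^\alpha P_i)_{|\alpha|\le k-m_i}$ is formally integrable, with characteristic cone $\{p_1=\dots=p_c=0\}$. Moreover $\mathcal H^\bullet(P)_x$ is the cohomology of the Koszul complex*
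$$\Bigl(C_x^\infty\otimes\textstyle\bigwedge^\bullet\mathbb C^c,\ \sum_i P_i\,e_i\wedge\Bigr).$$

*Proof.* Filter the Koszul complex of the right multiplications by the $P_i$ on $\mathcal D$, giving $e_i$ weight $m_i$. The associated graded complex is $\mathcal O$ tensored with the Koszul resolution of $S/(p_1,\dots,p_c)$. By induction on the order, the filtered complex resolves $\mathcal M$, and
$$\mathcal D_j\cap\sum\mathcal DP_i=\sum\mathcal D_{j-m_i}P_i .$$
Hence $\operatorname{gr}\mathcal M=\mathcal O\otimes S/(p_1,\dots,p_c)$, and all the assertions follow. ∎

**Lemma 2.2.** *Let $P$ be formally integrable. There is a finitely generated graded $S$-module $M$ whose support agrees with $V_x$ away from $0$. There is also a finite free resolution of $\mathcal M$, given by right multiplication by matrices $D_0,D_1,\dots$, with integer weights $a_{qi}$ such that*
$$\operatorname{ord}(D_q)_{ij}\le a_{q+1,i}-a_{qj}.$$
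*The terms of exactly these orders, with coefficients frozen at $x$, form matrices $D_q^0(\xi)$ that give a graded free resolution of $M$.*

*Proof.* This is the usual construction; compare [Ma, P2]. Consider $\mathcal D$-modules $\mathcal N$ with an exhaustive filtration that is bounded below. Call $\mathcal N$ admissible if each $\operatorname{gr}_j\mathcal N$ is free of finite rank over $\mathcal O$ and $N=\operatorname{gr}\mathcal N\otimes_{\mathcal O}\mathbb C$ is finitely generated over $S$.

Filter $\mathcal M$ by the $\mathcal M_j$ for $j\ge k$ and by $0$ for $j<k$. In degrees above $k$, the resulting module $M$ agrees with the cokernel of the transposed principal symbol at $x$. So $\mathcal M$ is admissible and $M$ has the stated support.

Let $\mathcal N$ be admissible. Lift a minimal set of homogeneous generators of $N$ to obtain a filtered map $\mathcal L\to\mathcal N$, with $\mathcal L$ free. Nakayama's lemma for the local ring $\mathcal O$, applied in each degree, shows that $\operatorname{gr}\mathcal L\to\operatorname{gr}\mathcal N$ is onto. Hence $\mathcal L\to\mathcal N$ is onto at every level of the filtration.

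Give the kernel $\mathcal N'$ the induced filtration. The sequence
$$0\to\operatorname{gr}\mathcal N'\to\operatorname{gr}\mathcal L\to\operatorname{gr}\mathcal N\to0$$
is exact and splits over $\mathcal O$ in each degree. Thus $\mathcal N'$ is admissible, and $N'$ is the first syzygy module of $N$. Iterate. The process stops by Hilbert's syzygy theorem. ∎

The operators $D_q$, acting on columns of smooth germs, compute $\mathcal H^\bullet(P)_x$.

Suppose that $P$ is elliptic. Then the symbol complex is exact for real $\xi\ne0$ at $x$, and hence near $x$. So the complex has a properly supported pseudodifferential parametrix:
$$D_{q-1}E_{q-1}+E_qD_q=I-\Theta_q,$$
with $\Theta_q$ smoothing. (See [AB]; the weights are removed by order reductions.) If $u$ is a distribution and $D_qu$ is smooth, then $u'=E_qD_qu+\Theta_qu$ is smooth and $D_qu'=D_qu$. **It therefore suffices to find distribution solutions.**

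## 3. A compactly supported solution

We need a version of Pliś's example with constant principal part, no terms of the next lower order, and Gevrey coefficients. The method of passing from one exponential mode to the next is that of Pliś and Cohen; see [Pl, H2]. We give a complete proof.

**Proposition 3.1.** *Let $\sigma>1$. For all sufficiently large $m$ the following hold.*

(i) *On $\mathbb C$ there are a function $v\ne0$ and an operator $A$ of order at most $m-2$ with $(\partial_{\bar w}^m+A)v=0$.*

(ii) *On $\mathbb R^3$ there are a function $v\ne0$ and an operator $A$ of order at most $2m-2$ with $(\Delta^m+A)v=0$.*

*In both cases, $v$ and the coefficients of $A$ belong to $G^\sigma$ and have compact support.*

*Proof.* Fix $\sigma_0\in(1,\sigma)$ and an even integer $l\ge4$ with $\sigma_0+2/(l-3)\le\sigma$. Put
$$p=2l+3,\qquad a=p-2,\qquad \kappa=1+1/p,\qquad \beta=l-3+1/p .$$

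**Step 1: a special function.** Let
$$F(s)=\int_{\mathbb R}\exp\Bigl(is\xi-\frac{\xi^{p+1}}{p+1}\Bigr)d\xi .$$
Then $F(0)>0$. Since $4$ divides $p+1$, integration by parts gives $F^{(p)}=sF$.

Move the contour to $\operatorname{Im}\xi=\eta$, where $\eta$ is a small positive multiple of $\operatorname{sgn}(\operatorname{Re}s)|\operatorname{Re}s|^{1/p}$, and use
$$\operatorname{Re}(\xi+i\eta)^{p+1}\ge\tfrac12\xi^{p+1}-C\eta^{p+1}\qquad(\xi\in\mathbb R).$$
Together with Cauchy's inequalities on unit discs, this gives
$$|F^{(h)}(s)|\le C_h\exp\bigl(-c|\operatorname{Re}s|^\kappa+C|\operatorname{Im}s|^\kappa\bigr),\tag{3.1}$$
where $c,C>0$ do not depend on $h$.

Let $H$ solve $H^{(p)}=-sH$, with $H^{(p-1)}(0)=1/F(0)$ and all lower derivatives zero at $0$. Put $H_h=(-1)^hH^{(p-1-h)}$ for $0\le h<p$. The derivative of $\sum H_hF^{(h)}$ is $FH^{(p)}+F^{(p)}H=0$. Hence
$$\sum_{h=0}^{p-1}H_hF^{(h)}=1,\qquad |H_h(s)|\le C\exp(C|s|^\kappa).\tag{3.2}$$
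For the bound, note that on $|s|\le r$, $r\geq1$, the vector $(r^{-h/p}H^{(h)})_{h<p}$ solves a linear system whose matrix has norm at most $r^{1/p}$. Now apply Gronwall's inequality.

**Step 2: exact modes.** On the cylinder $(t,y)\in\mathbb R\times\mathbb R/2\pi\mathbb Z$, put $L=\partial_t+i\partial_y$, $D=-i\partial_y$ and
$$Q=(L^p-tD^a)^l-D^{al-1}.$$
Then $Q-L^{pl}$ has order at most $pl-2$.

For $k\ge1$ put $\nu_k=k^l$ and $\omega_k=\nu_k^{a/(p+1)}$. Our choice of exponents gives
$$(\omega_kk^{-2})^\kappa=k^\beta.\tag{3.3}$$
Let $E_k=b_ke^{\nu_k(t+iy)}$, where $b_1=1$ and $b_{k+1}=b_ke^{-(\nu_{k+1}-\nu_k)/k}$. Thus $|E_{k+1}|=|E_k|$ at $t=1/k$. Define
$$U_k=E_k\,F\bigl(\omega_k(t-1/k)\bigr).$$
Since $LE_k=0$ and $DU_k=\nu_kU_k$, we have $(L^p-tD^a)U_k=-\nu_k^ak^{-1}U_k$. Therefore $QU_k=0$.

**Step 3: gluing the modes.** Let $R\ge4$ be an integer. It will be fixed in Step 4, independently of $m$. Take $\chi\in G^{\sigma_0}(\mathbb R)$ supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Put
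$$\chi_k(t)=\chi\bigl(k^2(t-1/k)/R\bigr).$$
Choose $k_0$ so large that $t>0$ and $|1/t-k|\le2R+1$ on $\operatorname{supp}\chi_k$ for all $k\ge k_0$. Define
$$v_0=\sum_{k\ge k_0}\chi_kU_k .$$
This sum is locally finite for $t>0$ and vanishes for $t\le0$.

Let $j\ge j_0:=k_0+3R$ and $I_j=[\frac1{j+1},\frac1{j-1}]$. Near $I_j$ we have $\chi_j=1$, and only indices with $|k-j|\le3R$ contribute to $v_0$. Consider the differential operator
$$\Lambda_j=E_j^{-1}\sum_{h=0}^{p-1}H_h\bigl(\omega_j(t-1/j)\bigr)\,\omega_j^{-h}L^h\prod_{0<|k-j|\le3R}\frac{D-\nu_k}{\nu_j-\nu_k}.$$
Near $I_j$, the product sends $v_0$ to $U_j$. So by (3.2),
$$\Lambda_jv_0=1\quad\text{for }t\in I_j.\tag{3.4}$$

By translating and rescaling one $G^{\sigma_0}$ function, choose $\theta_j(t)$ equal to $0$ for $t\le1/(j+1)$ and to $1$ for $t\ge1/j$. Then $\psi_j=\theta_j-\theta_{j-1}$ is supported in $I_j$, and $\sum_{j\ge j_0}\psi_j=1$ on $(0,1/j_0]$.

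For $m\ge\max(pl+1,\,6R+p+2)$, define
$$\widetilde Q=\bigl(L+m(m-1)\bigr)L^{m-pl-1}Q,\qquad B=\sum_{j\ge j_0}\psi_j\cdot(\widetilde Qv_0)\cdot\Lambda_j,$$
with $B=0$ for $t\le 0$. The operator $B$ has order at most $m-2$. By (3.4),
$$(\widetilde Q-B)v_0=0\quad\text{for }0<t<1/j_0.\tag{3.5}$$

**Step 4: regularity at $t=0$.** Fix a real point with $t\in I_j$, and let $\Pi$ be the complex polydisc of radius $j^{-2}$ about it. Let $|k-j|\le3R$, with $j$ large depending on $R$. The formula
$$E_{k+1}/E_k=\exp\bigl((\nu_{k+1}-\nu_k)(t+iy-1/k)\bigr)$$
shows that on $\Pi$
$$|E_k/E_j|\le\exp(C_Rj^{l-3}).\tag{3.6}$$
The value of $|E_{k+1}|$ at $t=1/(k+1)$ is the value of $|E_k|$ at $t=1/k$ multiplied by $\exp(-(k+1)^{l-1}/k)$. Hence on $\Pi$
$$|E_j|\le C\exp(-cj^{l-1}).\tag{3.7}$$

By (3.1)–(3.3), the functions $H_h(\omega_j(t-1/j))$ and $F^{(h)}(\omega_k(t-1/k))$ are $O(\exp(C_*j^\beta))$ on $\Pi$. If the centre of $\Pi$ lies in $\operatorname{supp}\chi_k'$, then $|\operatorname{Re}t-1/k|\ge Rj^{-2}/4$ on $\Pi$. In that case we have the better bound
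$$F^{(h)}\bigl(\omega_k(t-1/k)\bigr)=O\bigl(\exp((C_*-c_*R^\kappa)j^\beta)\bigr).\tag{3.8}$$
The constants $c_*,C_*>0$ depend only on $l$. Fix $R$ so that $c_*R^\kappa\ge2C_*+2$.

Since $\widetilde QU_k=0$, every term of $\widetilde Qv_0$ contains a derivative of some $\chi_k$. So near the centre of $\Pi$, each coefficient of the $j$-th summand of $B$ is a sum of boundedly many terms $\psi_j\chi_k^{(h)}f$, with $1\le h\le m$ and $f$ holomorphic on $\Pi$. Discard the terms that vanish near the centre. For the others, (3.6), (3.8) and $\beta>l-3$ give
$$\sup_\Pi|f|\le Cj^C\exp(-2j^\beta+C_Rj^{l-3})\le C'\exp(-\tfrac32j^\beta).$$
By (3.6) and (3.7), the last bound also holds for $U_k$.

Now use Cauchy's inequalities and Leibniz's rule. If $b$ is $v_0$ or a coefficient of $B$, then
$$|\partial^\alpha b|\le C^{|\alpha|+1}\,|\alpha|!^{\sigma_0}\,j^{2|\alpha|}e^{-j^\beta}\qquad(t\in I_j).$$
The right side tends to $0$ as $j\to\infty$, and it is at most $C_1^{|\alpha|+1}|\alpha|!^{\sigma_0+2/\beta}$. So $b$ is flat at $t=0$ and belongs to $G^\sigma$. In particular, (3.5) holds for all $t<1/j_0$.

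**Step 5: passage to the plane.** Put $w=e^{-t-iy}$. Then $L=-2\bar w\partial_{\bar w}$, and
$$(-2\bar w)^m\partial_{\bar w}^m=L(L+2)\cdots(L+2m-2)=L^m+m(m-1)L^{m-1}+\cdots.$$
Therefore, on $\mathbb C\setminus\{0\}$,
$$(-2\bar w)^{-m}(\widetilde Q-B)=\partial_{\bar w}^m+A',\qquad \operatorname{ord}A'\le m-2 .$$

Let $v=v_0+\theta_{j_0+1}(t)$. This function equals $1$ near $w=0$ and vanishes for $|w|\ge1$. It satisfies $(\partial_{\bar w}^m+A')v=0$ near the unit circle.

At every point of the open unit disc, some derivative of $v$ of order at most $m-2$ is nonzero. Indeed, if $t\in I_j$ with $j\ge j_0$, then $\nu_j^{-1}\Lambda_jDv=1$. If $t\ge1/j_0$, then $\prod_k(1-D/\nu_k)v=1$, where the product runs over the at most $6R$ indices with $t\in\operatorname{supp}\chi_k$. So the operator
$$A''=-\frac{\partial_{\bar w}^mv}{\sum_{|\alpha|\le m-2}|\partial^\alpha v|^2}\sum_{|\alpha|\le m-2}\overline{\partial^\alpha v}\;\partial^\alpha$$
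has $G^\sigma$ coefficients in the open disc, and $(\partial_{\bar w}^m+A'')v=0$ there.

With a $G^\sigma$ partition of unity, combine $A''$ in the disc, $A'$ near the circle, and $0$ outside. This proves (i).

**Step 6: three dimensions.** Put $r=(x_1^2+x_2^2)^{1/2}$ and $w=r-3+ix_3$. Let $v,A$ be as in (i). The function $\tilde v=r^{-1/2}v(w)$ is supported in a solid torus, and
$$\Delta^m\tilde v=r^{-1/2}\Bigl(4\partial_w\partial_{\bar w}+\frac1{4r^2}\Bigr)^mv .$$
Since $\partial_w^m\partial_{\bar w}^mv=-\partial_w^mAv$, the right side is an operator of order at most $2m-2$ applied to $\tilde v$. Cutting off its coefficients outside a neighbourhood of the torus proves (ii). ∎

## 4. The counterexamples

Apply Proposition 3.1 with an index $\sigma'\in(1,\sigma)$ and with $m$ even. By translation and dilation, the interior of any ball supports a pair $(v,A)$ as in the proposition, with $\int|v|^2=1$. Write ${}^tA$ for the formal transpose of $A$.

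### Proof of Theorem A

**The discs.** List the products $Z_k\times W_k$ of open discs in $\mathbb C$ with rational centres and radii, so that each product occurs infinitely often in each residue class of $k$ modulo $3$. Choose $z_k\in Z_k$. Inductively choose pairwise disjoint closed discs $\Delta_k$ of area less than $2^{-k}\varepsilon$, with $\Delta_k\subset W_k$ whenever the earlier discs do not cover $W_k$. Put
$$\Gamma=\mathbb C\setminus\bigcup_k\operatorname{int}\Delta_k .$$
An open disc that meets $\Gamma$ is not covered by finitely many $\Delta_k$. Hence:

$(*)$ For every $x\in\mathbb C\times\Gamma$, each residue class modulo $3$ contains a sequence of indices along which the sets $\{z_k\}\times\Delta_k$ converge to $x$.

**The operator.** Take pairs $(v_k,A_k)$ supported in $\operatorname{int}\Delta_k$. Put $B_k={}^tA_k$ if $k\equiv0,1$, and $B_k=-A_k$ if $k\equiv2 \pmod 3$. For positive integers $N_k$ and numbers $\varepsilon_k>0$, put
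$$g_k=\varepsilon_k(z-z_k)^{N_k}\,\overline{v_k(w)},$$
and define
$$T=\partial_{\bar w}^m+\sum_k\frac1{N_k}B_k\,(z-z_k)\partial_z+\sum_{k\equiv1}g_k,\qquad g=\sum_{k\equiv0}g_k .$$

Since $\sigma'<\sigma$, we can choose first $N_k$ large and then $\varepsilon_k$ small so that
$$|\partial^\alpha b|\le2^{-k}|\alpha|!^\sigma\qquad\text{for } |z|\le k\text{ and all }\alpha,$$
whenever $b$ is $g_k$ or a coefficient of $N_k^{-1}B_k(z-z_k)\partial_z$. The series then converge in $C^\infty$, and their sums belong to $G^\sigma$.

The operator $T-\partial_{\bar w}^m$ has order at most $m-1$. Its coefficients are holomorphic in $z$ and flat on $\mathbb C\times\Gamma$. By Lemma 2.1, $P=(\partial_{\bar z},T)$ is elliptic and formally integrable. The compatibility conditions for $\partial_{\bar z}u=f_1$, $Tu=f_2$ are generated by $Tf_1=\partial_{\bar z}f_2$. The pair $(0,g)$ satisfies this condition.

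**The obstruction.** For $f$ smooth near $\{z_k\}\times\Delta_k$, put
$$\ell_k(f)=\frac1{\varepsilon_kN_k!}\int_{\Delta_k}v_k(w)\,(\partial_z^{N_k}f)(z_k,w),$$
where the integral is with respect to area. For smooth $u$ we have $\partial_z^{N}((z-z_k)\partial_zu)=N\partial_z^Nu$ at $z=z_k$. Moreover, $\int v_k(\partial_{\bar w}^m+{}^tA_k)\varphi=0$ for every smooth $\varphi$. Consequently
$$\ell_k(Tu)=0,\qquad \ell_k(g)=1\qquad(k\equiv0),\tag{4.1}$$
$$\ell_k(Tu)=\int|v_k(w)|^2\,u(z_k,w)\qquad(k\equiv1).\tag{4.2}$$

**Proof of (a).** A distribution solution near $x$ is smooth by ellipticity. Its existence contradicts (4.1) and $(*)$.

Next, split the sequence of indices $k\equiv0$ given by $(*)$ into infinitely many disjoint infinite sets $J$. By (4.1), the pairs $(0,\sum_{k\in J}g_k)$ have linearly independent classes in $\mathcal H^1(P)_x$.

**Proof of (b).** The assertion about formal solutions holds because the coefficients of $T-\partial_{\bar w}^m$ are flat at $x$. By (4.2) and $(*)$, an actual solution vanishes at every point of $\mathbb C\times\Gamma$ in its domain.

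It remains to show that if a smooth function vanishes on $\mathbb C\times\Gamma$ within an open set, then so do its first derivatives. This is clear for derivatives in the $z$-plane. The circles $\partial\Delta_k$ lie in $\Gamma$, so the derivative in any fixed real direction of the $w$-plane vanishes where a circle is tangent to that direction. Every point of $\Gamma$ is a limit of such circles, and the claim follows by continuity. Induction gives vanishing to infinite order.

**Proof of (c).** For $k\equiv2$, the function
$$u_k=(z-z_k)^{-N_k}v_k(w)$$
solves $Pu_k=0$ outside the compact set $\{z_k\}\times\Delta_k$, because
$$Tu_k=(z-z_k)^{-N_k}(\partial_{\bar w}^m+A_k)v_k=0 .$$
By $(*)$, every neighbourhood of $x$ contains one of these compact sets.

Let $W$ be a ball about $x$ containing $\{z_k\}\times\Delta_k$, and fix $w$ with $v_k(w)\ne0$. A holomorphic function on the disc $\{z:(z,w)\in W\}$ cannot agree with $u_k(\cdot,w)$ near the boundary. So no solution on $W$ agrees with $u_k$ outside a compact subset of $W$. ∎

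### Necessity in Theorems B and C

Write
$$\mathbb R^n=\mathbb C_z\times\mathbb R^{n_1}_{x_1}\times\dots\times\mathbb R^{n_q}_{x_q}\times\mathbb R^{n_0}_t,\qquad n_1,\dots,n_q\in\{2,3\}.$$
On $\mathbb R^{n_i}$, let $T_i^0$ be $\partial_{\bar w}^m$ if $n_i=2$ and $\Delta^m$ if $n_i=3$. Choose pairs $(v_{ik},A_{ik})$ supported in disjoint balls of $\mathbb R^{n_i}$ that converge to $0$ as $k\to\infty$. Put $B_{ik}={}^tA_{ik}$ for even $k$, and $B_{ik}=-A_{ik}$ for odd $k$. With $N_k$ large as above, define
$$T_i=T_i^0+\sum_kN_k^{-1}B_{ik}\,z\partial_z .$$

The operators $\partial_{\bar z},T_1,\dots,T_q,\partial_{t_1},\dots,\partial_{t_{n_0}}$ commute. Their principal symbols involve disjoint sets of variables. By Lemma 2.1 they define a formally integrable elliptic system, whose characteristic cone has dimension $n-1-q-n_0$.

*This system has $\mathcal H^q\ne0$ at the origin.* Take $\varepsilon_k>0$ small, and let
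$$g=\sum_{k\text{ even}}\varepsilon_kz^{N_k}\prod_i\overline{v_{ik}(x_i)} .$$
Let $e_i$ be the Koszul generator corresponding to $T_i$. The cochain $g\,e_1\wedge\dots\wedge e_q$ is closed. If it were exact, we would have $g=\sum_i T_iu_i$ near $0$, with $u_i$ smooth. But for large even $k$ the functional
$$f\mapsto\int\prod_iv_{ik}(x_i)\;(\partial_z^{N_k}f)(0,x_1,\dots,x_q,0)$$
annihilates each $T_iu_i$ and does not annihilate $g$.

*If $n_0=0$, the Hartogs property fails at the origin.* This follows as in (c), using the singular solutions $z^{-N_k}\prod_iv_{ik}(x_i)$ with $k$ odd.

For Theorem B, let $1\le q<\min(d,\lfloor n/2\rfloor)$. Take $n_1=\dots=n_q=2$ and $n_0=n-2q-2$. The characteristic cone has dimension $q+1\le d$.

For Theorem C, let $n/2\le d\le n-2$, so that $n\ge4$. Take $n_0=0$ and $q=\lfloor n/2\rfloor-1$. Let all the $n_i$ equal $2$, except that one equals $3$ if $n$ is odd. The characteristic cone has dimension $\lceil n/2\rceil\le d$.

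In both cases, take the direct sum with the system
$$(\partial_1^2+\dots+\partial_{d+1}^2,\ \partial_{d+2},\dots,\partial_n),$$
written with the same order $k$ as in Lemma 2.1. The characteristic cone then has dimension exactly $d$, and the failure persists. ∎

## 5. Constant coefficients on a cross-polytope

From now on, $|x|=\sum|x_\nu|$, and balls refer to this norm. Put
$$\Omega_n=\{x\in\mathbb R^n:|x|<1\},\qquad\rho(x)=1-|x| .$$
For integers $\gamma\ge1$, let
$$X_n^\gamma=\bigl\{u\in C^\infty(\Omega_n):\ \sup\rho^{\gamma+|\alpha|}|\partial^\alpha u|<\infty\text{ for all }\alpha\bigr\}.$$
Then $X_n=\bigoplus_{\gamma\ge1}X_n^\gamma$ is a graded $S$-module, with $\xi_\nu$ acting as $\partial_\nu$. It depends on the choice of linear coordinates.

We use the following conventions.

- All modules are graded, and $S_j=\mathbb C[\xi_1,\dots,\xi_j]$.
- $N[f]$ is the kernel of $f$ on $N$.
- $N\approx N'$ means that $N$ and $N'$ are isomorphic in all sufficiently large degrees.
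- A polynomial in $S_j$ is *elliptic* if it is homogeneous of positive degree and has no zero in $\mathbb R^j\setminus\{0\}$.
- A finitely generated $S_j$-module is *elliptic* if its support has no nonzero real point.

An elliptic module is annihilated by an elliptic polynomial: take a homogeneous sum of powers of the polynomials $f\bar f$, where $f$ runs over homogeneous generators of the annihilator.

If $M$ is finitely generated over a graded quotient of $S$ and $N\approx0$, then each $\operatorname{Ext}^q(M,N)$ and each $\operatorname{Tor}_q(M,N)$ is $\approx0$. This is seen by resolving $M$ by finitely generated free modules.

Fix a Whitney partition of unity $\sum\phi_i=1$ on $\Omega_n$. Thus there are points $x_i\in\Omega_n$, with $r_i=\rho(x_i)$, such that
$$\operatorname{supp}\phi_i\subset B(x_i,r_i/4),\qquad |\partial^\alpha\phi_i|\le C_\alpha r_i^{-|\alpha|},$$
and the balls $B(x_i,r_i/2)$ have bounded overlap.

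**Lemma 5.1.** *Let $1\le j\le n$, and let $p\in S_j$ be elliptic of degree $k$. Then $p(\partial):X_n^\gamma\to X_n^{\gamma+k}$ is onto for every $\gamma\ge1$.*

*Proof.* There is a Schwartz function $\mu_0$ on $\mathbb R$, supported in $[2,\infty)$, with integral $1$ and all higher moments zero. Indeed, [St, Ch. VI, §3.2] provides a continuous, rapidly decreasing function on $[1,\infty)$ with these moments. Take its multiplicative convolution with a test function on $(2,3)$ of integral $1$.

Let $f\in X_n^{\gamma+k}$. The functions
$$f_i=r_i^{\gamma+k}(\phi_if)(x_i+r_i\,\cdot)$$
are supported in $B(0,1/4)$ and form a bounded set in $\mathcal S(\mathbb R^n)$. Choose signs $s_\nu=\pm1$ with $\sum_\nu s_\nu x_{i,\nu}=1-r_i$, and put $\mu_i(y)=\prod_{\nu\le j}\mu_0(s_\nu y_\nu)$. Only finitely many different functions $\mu_i$ occur.

The function $1-\hat\mu_i$ is flat at $0$. Its quotient by the symbol of $p(\partial)$ is therefore smooth on $\mathbb R^j$, with bounded derivatives. Apply this Fourier multiplier to $f_i$ in the first $j$ variables. We obtain a bounded family $w_i\in\mathcal S(\mathbb R^n)$ with
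$$p(\partial)w_i=f_i-\mu_i*f_i,$$
where the convolution is in those variables.

Put $u_i(x)=r_i^{-\gamma}w_i((x-x_i)/r_i)$. The function $\mu_i*f_i$ is supported where $\sum s_\nu x_\nu>1$. This half-space is preserved by $x\mapsto x_i+r_ix$ and is disjoint from $\Omega_n$. So $p(\partial)u_i=\phi_if$ on $\Omega_n$. Moreover, for every $N$,
$$|\partial^\alpha u_i(x)|\le C_{\alpha,N}\,r_i^{-b}\bigl(1+|x-x_i|/r_i\bigr)^{-N},\qquad b=\gamma+|\alpha|\ge1 .$$

Since $\rho(x)\le r_i+|x-x_i|$, we have $(1+|x-x_i|/r_i)^{-1}\le\min(1,r_i/\rho(x))$. By bounded overlap, the sum of $(1+|x-x_i|/r_i)^{-n-1}$ over the indices with $2^{-a-1}<r_i\le2^{-a}$ is bounded, uniformly in $a$ and $x$. Taking $N=n+b+2$, we get
$$\sum_i|\partial^\alpha u_i(x)|\le C\sum_{a\ge0}2^{ab}\min\bigl(1,2^{-a}/\rho(x)\bigr)^{b+1}\le C'\rho(x)^{-b}.$$
Thus $u=\sum u_i$ belongs to $X_n^\gamma$ and solves $p(\partial)u=f$. ∎

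The next lemma is a Cauchy–Kovalevskaya theorem. We follow Nagumo's method [Na], with interior elliptic estimates in place of Cauchy's inequalities. Write $x=(y,t)\in\mathbb R^{n-1}\times\mathbb R$.

**Lemma 5.2.** *Let $p\in S_{n-1}$ be elliptic, and let*
$$h=\xi_n^k+\sum_{i=1}^kh_i\,\xi_n^{k-i},$$
*with $h_i\in S_{n-1}$ homogeneous of degree $i$. Suppose that the coefficients of the $h_i$ are sufficiently small, depending only on $n$, $p$ and $k$. Then for every $\gamma\ge1$ the map*
$$X_n^\gamma[p]\to X_n^{\gamma+k}[p]\oplus\bigoplus_{i=0}^{k-1}X_{n-1}^{\gamma+i}[p],\qquad u\mapsto\bigl(h(\partial)u,\ (\partial_t^iu|_{t=0})_{i<k}\bigr),$$
*is bijective.*

*Proof.* Let $Z^\gamma$ be the Banach space of continuous functions on $\Omega_n$ that satisfy $p(\partial_y)u=0$ on every slice $t=\text{const}$ and have finite norm $\|u\|_\gamma=\sup\rho^\gamma|u|$.

On a slice, the interior elliptic estimate bounds $|\partial_{y_\nu}u|$ at the centre of a ball of radius $r$ by $C_pr^{-1}$ times the supremum of $|u|$ on the ball. This estimate also shows that $\partial_{y_\nu}u$ is jointly continuous. Taking $r=\rho/(\gamma+1)$ gives
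$$\|\partial_{y_\nu}u\|_{\gamma+1}\le eC_p(\gamma+1)\|u\|_\gamma .$$
The operator $Ju(y,t)=\int_0^tu(y,t')\,dt'$ commutes with $\partial_y$ and satisfies
$$\|Ju\|_\gamma\le\gamma^{-1}\|u\|_{\gamma+1}.$$
So $J\partial_{y_\nu}$ has norm at most $2eC_p$ on every $Z^\gamma$. If the $h_i$ are small, the operator $\Phi=\sum_ih_i(J\partial_y)$ has norm at most $1/2$ on every $Z^\gamma$.

Given Cauchy data $\varphi_i\in X_{n-1}^{\gamma+i}[p]$, the function $\sum_{i<k}t^i\varphi_i(y)/i!$ belongs to $X_n^\gamma[p]$. This holds because both $|t|$ and $\rho$ are at most $1-|y|$. We may therefore assume that the Cauchy data vanish.

Then $u=J^kg$ with $g=\partial_t^ku$, and the equation $h(\partial)u=f$ becomes $(I+\Phi)g=f$. This has a unique solution $g\in Z^{\gamma+k}$. The function $u=J^kg$ satisfies $\partial_t^iu\in Z^{\gamma+i}$ for $i\le k$. Differentiating the equation gives the same for all $i$. The estimate for $\partial_y$ then shows that $u\in X_n^\gamma$. ∎

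We deduce an analogue, for the modules $X_n$, of Kashiwara's form of the Cauchy–Kovalevskaya theorem [Ka].

**Lemma 5.3.** *Let $M$ be a finitely generated $S_n$-module annihilated by polynomials $p$ and $h$ as in Lemma 5.2. Then for all $q$,*
$$\operatorname{Ext}^q_{S_n}(M,X_n)\approx\operatorname{Ext}^q_{S_{n-1}}(M,X_{n-1}).$$

*Proof.* Let $f$ be a homogeneous nonzerodivisor in a graded quotient $\Lambda$ of $S_n$. Suppose that $M$ is a $\Lambda/f$-module, and that $N$ is a $\Lambda$-module with $N/fN\approx0$. In the change of rings spectral sequence
$$\operatorname{Ext}^a_{\Lambda/f}\bigl(M,\operatorname{Ext}^b_\Lambda(\Lambda/f,N)\bigr)\Rightarrow\operatorname{Ext}_\Lambda^{a+b}(M,N),$$
all terms with $b\geq1$ are $\approx0$. Hence $\operatorname{Ext}^q_\Lambda(M,N)\approx\operatorname{Ext}^q_{\Lambda/f}(M,N[f])$.

Put $R=S_n/(p,h)$ and $R'=S_{n-1}/(p)$. By Lemmas 5.1 and 5.2, this observation gives
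$$\operatorname{Ext}^q_{S_n}(M,X_n)\approx\operatorname{Ext}^q_R(M,X_n[p][h]),$$
$$\operatorname{Ext}^q_{S_{n-1}}(M,X_{n-1})\approx\operatorname{Ext}^q_{R'}(M,X_{n-1}[p]).$$

The ring $R$ is free over $R'$, with basis $1,\xi_n,\dots,\xi_n^{k-1}$. By Lemma 5.2, the $R$-linear map
$$X_n[p][h]\to\operatorname{Hom}_{R'}(R,X_{n-1}[p]),\qquad u\mapsto\bigl(a\mapsto(a(\partial)u)|_{t=0}\bigr),$$
is bijective in all positive degrees. Finally, because $R$ is free over $R'$,
$$\operatorname{Ext}_R^q\bigl(M,\operatorname{Hom}_{R'}(R,N')\bigr)=\operatorname{Ext}^q_{R'}(M,N')$$
for every $R'$-module $N'$. ∎

A *complete intersection* is a quotient $C=S/(f_1,\dots,f_c)$ by a homogeneous regular sequence. It is Cohen–Macaulay of dimension $n-c$.

**Lemma 5.4.** *Given finitely many elliptic complete intersections, there are real linear coordinates in which each of them, say $C$ of dimension $e$, satisfies*
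$$\operatorname{Ext}_S^q(C,X_n)\approx0\qquad\text{for }q\ge\min\bigl(n-e,\max(e,1)\bigr).$$

*Proof.* Let $V$ be the support of $C$, and put $j_C=\min(n,\max(2e,1))$. Let $\pi_j:\mathbb C^n\to\mathbb C^j$ be the projection to the first $j$ coordinates.

*General position.* The set $\operatorname{Im}V=\{\operatorname{Im}\zeta:\zeta\in V\}$ is a semialgebraic cone in $\mathbb R^n$ of dimension at most $2e$. The real linear maps $\mathbb R^n\to\mathbb R^j$ that kill some unit vector of this cone form a semialgebraic set of dimension at most $2e-1+j(n-1)$. This is less than $jn$ when $j\ge2e$.

Since $V$ has no nonzero real point, it follows that in generic real coordinates
$$V\cap\pi_j^{-1}(\mathbb R^j)=\{0\}\qquad(j_C\le j\le n).$$
Choose coordinates in which this holds for all the given $C$.

In particular $V\cap\ker\pi_j=\{0\}$, so $C$ is finite over $S_j$. Its support over $S_j$ is $\pi_j(V)$, so it is an elliptic $S_j$-module. Hence for $j_C\le j<n$, the module $C$ is annihilated by an elliptic polynomial $p_{C,j}\in S_j$, and by a homogeneous polynomial $h_{C,j}\in S_{j+1}$ that is monic in $\xi_{j+1}$.

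*Rescaling.* For $j=1,\dots,n-1$ in turn, fix the polynomials $p_{C,j}$ and $h_{C,j}$, and then take $\delta\xi_{j+1}$ as the new $(j+1)$-st coordinate. After $h_{C,j}$ is made monic again, its lower coefficients are multiplied by positive powers of $\delta$. For small $\delta>0$, the smallness hypothesis of Lemma 5.2 holds for every $C$. The earlier choices are unaffected.

*Conclusion.* Repeated use of Lemma 5.3 gives
$$\operatorname{Ext}^q_S(C,X_n)\approx\operatorname{Ext}^q_{S_j}(C,X_j),\qquad j=j_C .$$
As an $S_j$-module, $C$ is still Cohen–Macaulay of dimension $e$. By the Auslander–Buchsbaum formula its projective dimension is $j-e$. So the right side vanishes for $q>j-e$.

For $q=j-e$, the right side is a quotient of a finite sum of shifts of $X_j$, and it is annihilated by an elliptic polynomial of $S_j$. By Lemma 5.1 it is $\approx0$. It remains to note that $j_C-e=\min(n-e,\max(e,1))$. ∎

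**Proposition 5.5.** *Let $M$ be an elliptic $S$-module of dimension at most $d$, where $d\le n-1$. Put $q_0=\max\bigl(1,\min(d,\lfloor n/2\rfloor)\bigr)$.*

(i) *In suitable real linear coordinates, $\operatorname{Ext}^q_S(M,X_n)\approx0$ for all $q\ge q_0$.*

(ii) *If $d\le n-2$ and $2d<n$, then in suitable real linear coordinates $\operatorname{Tor}_q^S(M,X_n)\approx0$ for $q=0,1$.*

*Proof.* (i) We prove the following claim by downward induction on $q\ge q_0$. For every elliptic $M$ of dimension at most $d$, there is a finite family of elliptic complete intersections such that $\operatorname{Ext}^q(M,X_n)\approx0$ in any coordinates that satisfy the conclusion of Lemma 5.4 for this family.

For $q>n$, the claim follows from the syzygy theorem. For the inductive step, recall that $M$ has a finite filtration whose quotients are shifts of modules $S/\mathfrak p$, with $\mathfrak p$ a homogeneous prime containing $\operatorname{Ann}M$. So we may assume that $M=S/\mathfrak p$.

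Choose a homogeneous regular sequence in $\mathfrak p$ whose length is the height of $\mathfrak p$ and whose first member is elliptic. It defines an elliptic complete intersection $C$ of dimension $e\le d$. The prime $\mathfrak p$ is minimal in the support of $C$, hence associated to $C$. So, up to a shift, there is an exact sequence
$$0\to M\to C\to N\to0,$$
in which $N$ is elliptic of dimension at most $d$. It gives the exact sequence
$$\operatorname{Ext}^q(C,X_n)\to\operatorname{Ext}^q(M,X_n)\to\operatorname{Ext}^{q+1}(N,X_n).$$
Since $\min(n-e,\max(e,1))\le q_0$, it suffices to add $C$ to the family given by induction for $N$ and $q+1$. This proves the claim.

Now apply Lemma 5.4 to the union of the families for $M$ with $q_0\le q\le n$.

(ii) Choose a homogeneous regular sequence of length $n-d$ in $\operatorname{Ann}M$ whose first member $p$ is elliptic. Let $C$ be the quotient, and take coordinates as in Lemma 5.4 for $C$. The hypotheses give $n-d-1\ge\max(d,1)$. By the self-duality of the Koszul complex, up to a shift,
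$$\operatorname{Tor}_1(C,X_n)\cong\operatorname{Ext}^{n-d-1}(C,X_n)\approx0 .$$

By Lemma 5.1, $N\otimes X_n\approx0$ for every finitely generated $N$ annihilated by $p$. This applies to $M$, which settles $q=0$. It also applies to the kernel $N$ of a surjection $C'\to M$, where $C'$ is a finite sum of shifts of $C$. The exact sequence
$$\operatorname{Tor}_1(C',X_n)\to\operatorname{Tor}_1(M,X_n)\to N\otimes X_n$$
settles $q=1$. ∎

## 6. Variable coefficients

To perturb the coefficients, we first pass to Banach spaces. Write $\Omega=\Omega_n$ and $X=X_n$. For $\gamma\ge1$, let $Y^\gamma$ be the Banach space of distributions on $\Omega$ with finite norm
$$\|u\|_{Y^\gamma}=\sup_{x\in\Omega}\ \rho(x)^\gamma\,\bigl\|u(x+\rho(x)\,\cdot)\bigr\|_{H^{-\gamma}(B(0,1/2))}.$$
The following properties are immediate from the definition.

- $Y^\gamma$ contains $X^\gamma$, and contains $L^\infty(\Omega)$ continuously.
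- The inclusion and each $\partial_\nu$ are bounded maps $Y^\gamma\to Y^{\gamma+1}$.
- Multiplication by $a\in C^\infty(\overline\Omega)$ has norm at most $C_\gamma\|a\|_{C^\gamma}$ on $Y^\gamma$.

So $Y=\bigoplus_{\gamma\geq1} Y^\gamma$ is a graded $S$-module containing $X$.

**Lemma 6.1.** *Proposition 5.5 holds with $Y$ in place of $X$.*

*Proof.* Let $p\in S$ be an elliptic polynomial of degree $k$ that annihilates $M$. We claim that
$$p(\partial):Y^\gamma/X^\gamma\to Y^{\gamma+k}/X^{\gamma+k}$$
is bijective for every $\gamma\geq1$. Injectivity follows from interior elliptic estimates on the rescaled balls $B(x,\rho(x)/2)$.

For surjectivity, cut off a fundamental solution to obtain $E$ supported in $B(0,1/8)$, with $p(\partial)E=\delta+\omega$ and $\omega\in C_c^\infty$. Convolution with $E$ maps $H^s$ to $H^{s+k}$.

Given $f\in Y^{\gamma+k}$, define $f_i$ as in Lemma 5.1. These distributions are bounded in $H^{-\gamma-k}$. Put
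$$u=\sum_ir_i^{-\gamma}(E*f_i)\bigl((\cdot-x_i)/r_i\bigr).$$
Each ball $B(x,\rho(x)/2)$ meets the supports of boundedly many terms, and for these terms $r_i$ is comparable to $\rho(x)$. Thus $u\in Y^\gamma$. The functions $\omega*f_i$ are bounded in $C^\infty$, so $p(\partial)u-f\in X^{\gamma+k}$. This proves the claim.

It follows that $p$ acts bijectively in large degrees on $\operatorname{Ext}^q(M,Y/X)$ and on $\operatorname{Tor}_q(M,Y/X)$. It also acts as zero. So these modules are $\approx0$, and the long exact sequences finish the proof. ∎

**Lemma 6.2.** *Let $\mathcal B_0\xrightarrow{a}\mathcal B_1\xrightarrow{b}\mathcal B_2$ be an exact sequence of Banach spaces, and suppose that $b$ has closed range. If $a',b'$ are sufficiently close to $a,b$ in norm and $b'a'=0$, then $\ker b'=\operatorname{im}a'$.*

*Proof.* By the open mapping theorem, there is $C$ such that every element of the image of $a$ or $b$ has a preimage of at most $C$ times its norm. Suppose that $\|a-a'\|$ and $\|b-b'\|$ are at most $\delta$, where $C\delta\le1/6$.

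Let $b'f=0$. Choose $f_1$ with $bf_1=bf$ and $\|f_1\|\le C\delta\|f\|$. Then choose $u$ with $au=f-f_1$ and $\|u\|\le2C\|f\|$. The element $f-a'u$ lies in $\ker b'$ and has norm at most $3C\delta\|f\|\le\|f\|/2$. Iterate and sum the resulting series. ∎

Now let $P$ be formally integrable and elliptic, and take $x=0$. Let $M$ and $D_q$ be as in Lemma 2.2. Use the coordinates given by the relevant part of Proposition 5.5. For small $\varepsilon>0$, define operators near $\overline\Omega$ by
$$(D_q^\varepsilon)_{ij}=\varepsilon^{a_{q+1,i}-a_{qj}}\,(D_q)_{ij}(\varepsilon x,\varepsilon^{-1}\partial).$$
They form a complex, obtained from the original one by a dilation and by constant diagonal factors. As $\varepsilon\to0$, their coefficients converge in $C^\infty(\overline\Omega)$ to those of $D_q^0(\partial)$.

### Sufficiency in Theorem B

Let $q\ge q_0$, and put $\mathcal Y^j=\bigoplus_iY^{\gamma+a_{ji}}$. The complex $(\mathcal Y^\bullet,D^0)$ computes the part of degree $\gamma$ of $\operatorname{Ext}^\bullet(M,Y)$. By Lemma 6.1, we can fix $\gamma$ so large that it is exact at $\mathcal Y^q$ and at $\mathcal Y^{q+1}$. In particular, $D_q^0$ has closed range.

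On these spaces $D^\varepsilon\to D^0$ in operator norm. By Lemma 6.2, the complex $(\mathcal Y^\bullet,D^\varepsilon)$ is exact at $\mathcal Y^q$ for all small $\varepsilon$.

Let $f$ be a smooth germ with $D_qf=0$. For small $\varepsilon$, its rescaling is smooth on $\overline\Omega$ and is annihilated by $D_q^\varepsilon$. So it lies in $D^\varepsilon_{q-1}\mathcal Y^{q-1}$. Hence $D_{q-1}u=f$ has a distribution solution near $0$, and by Section 2 it has a smooth one. Thus $\mathcal H^q(P)_0=0$. ∎

### Sufficiency in Theorem C

Both $P$ and $D_0$ present the module $\mathcal M$. So on a fixed neighbourhood of $0$, their solution sheaves are identified by mutually inverse differential operators. It therefore suffices to treat $D_0$, changing solutions only inside that neighbourhood.

Put $\mathcal Y_j=\bigoplus_iY^{\gamma-a_{ji}}$, and consider the formal transposes
$$\mathcal Y_2\xrightarrow{\ {}^tD_1^\varepsilon\ }\mathcal Y_1\xrightarrow{\ {}^tD_0^\varepsilon\ }\mathcal Y_0\longrightarrow0.\tag{6.1}$$
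For $\varepsilon=0$, after conjugation by the signs $(-1)^{a_{ji}}$, this complex computes the parts of degree $\gamma$ of $\operatorname{Tor}_1(M,Y)$ and $\operatorname{Tor}_0(M,Y)$. By Lemma 6.1, we can fix $\gamma$ so large that it is exact. By Lemma 6.2, it remains exact for small $\varepsilon$.

Given $W$, take such an $\varepsilon$ with $\varepsilon\overline\Omega\subset W$, and put $W'=\varepsilon\Omega$. We work in the rescaled variables.

Let $u$ solve $D_0^\varepsilon u=0$ in a neighbourhood of $\overline\Omega$ with a compact set $K\subset\Omega$ removed. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $K$, and put
$$f=D_0^\varepsilon\bigl((1-\chi)u\bigr).$$
Then $f$ is smooth, has compact support in $\Omega$, and satisfies $D_1^\varepsilon f=0$.

The functional $\varphi\mapsto\langle\varphi,f\rangle$ is continuous on $\mathcal Y_1$ and vanishes on the image of ${}^tD_1^\varepsilon$. By the exactness of (6.1) and the open mapping theorem, it equals $\lambda\circ{}^tD_0^\varepsilon$ for some continuous functional $\lambda$ on $\mathcal Y_0$.

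The formula $v(\psi)=\lambda(\psi|_\Omega)$ defines a distribution supported in $\overline\Omega$, and $D_0^\varepsilon v=f$. Hence $(1-\chi)u-v$ is a solution on a full neighbourhood of $\overline\Omega$. It is smooth by ellipticity, and it equals $u$ outside $\overline\Omega$. This is the Hartogs property. ∎

Together with Section 4, this proves Theorems B and C.
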